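\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\half}{\frac{1}{2}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dv}{\mathfrak{d}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\thab}{\vartheta\left[{\alpha\atop\beta}\right]}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}
\title{The Theta Function on a Riemann Surface of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

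\begin{abstract}
We prove an analogue of Selberg's central limit theorem for the free
fermion partition function, that is, for the Riemann theta function on
a Jacobian. On a Weil--Petersson typical Riemann surface of large genus
$g$, the logarithm of the normalized squared modulus of a theta constant
with uniformly distributed real characteristics is asymptotically
Gaussian, with mean $-\half\log g$ and variance $\log g$. This is the
law obeyed by the determinant of a $g\times g$ complex Gaussian matrix.
We also show that every Riemann surface with a spectral gap and systole
bounded below has mean at most $-\half\log g+O(\log\log g)$, and that
the Gaussian law holds whenever this bound is nearly attained.
\end{abstract}

\section{Introduction}

This article determines the distribution of the free fermion partition
function on a Riemann surface $\Sigma$ as the genus $g$ tends to
infinity. The fermion has $2g$ unitary multipliers, described by real
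characteristics $\alpha,\beta$. Its two-point function is the Szeg\"o
kernel, and its partition function depends on the multipliers through a
theta constant \cite{Fay},\cite{ABMNV}. We study
\begin{equation}\label{Fdef}
F(\alpha,\beta)=\det(2\,\mathrm{Im}\,\Omega)^{\half}
\left|\thab(0|\Omega)\right|^2,
\qquad(\alpha,\beta)\in(\mathbb{R}/\mathbb{Z})^{2g},
\end{equation}
where $\Omega$ is the period matrix. This function has mean $1$. It is
also the determinant of the twisted Dirac Laplacian divided by its mean
over the multipliers \cite{ABMNV}. Our main result,
Theorem~\ref{ThMain}, is that
\begin{equation}\label{Kdef}
\cK(\Sigma)=\sup_{t\in\mathbb{R}}\left|\,
\mathrm{meas}\left\{\frac{\log F+\half\log g}{\sqrt{\log g}}\le t\right\}
-\frac{1}{\sqrt{2\pi}}\int_{-\infty}^te^{-x^2/2}dx\right|
\end{equation}
tends to zero in probability when $\Sigma$ is chosen from the
Weil--Petersson measure. The surface is held fixed in \eqref{Kdef}, and
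only the characteristics vary. The same law holds for $|\det X|^2/g!$,
where $X$ is a $g\times g$ matrix of independent standard complex
Gaussians \cite{Go}. The theorem is thus a counterpart, for the theta
function, of the theorems of Selberg \cite{Se} on the zeta function and
of Keating and Snaith \cite{KS} on characteristic polynomials.

The question comes from the program of Friedan and Shenker \cite{FS},
which views a conformal field theory through its partition functions in
all genera. Tuite and Zuevsky \cite{TZ1},\cite{TZ2} constructed the
Szeg\"o kernel, and the genus two fermion partition function, by sewing.
Their expansions describe a fixed genus near the boundary of moduli
space. In large genus, random matrix behavior is known for smooth
spectral statistics \cite{R},\cite{RW},\cite{N1},\cite{MM}, where $g$
tends to infinity before the spectral window shrinks. For logarithms of
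determinants and for Faltings' invariant, the term linear in $g$ is
studied in \cite{N2},\cite{JSS},\cite{JKSS}. The fluctuations in
\eqref{Kdef} have size $\sqrt{\log g}$ and lie beyond both kinds of
result.

\medskip
Section~\ref{SectTheta} recalls the theta function, the Szeg\"o kernel
and the Green function. It ends with the bosonization identity, which
expresses $F$ as the ratio of a determinantal density to a Coulomb gas
density.

\medskip
In Section~\ref{SectExp} we consider any surface whose spectral gap and
systole are bounded below. Revealing the points of the Coulomb gas one
at a time makes $F$ the final value of a positive martingale. This
resembles the row by row treatment of random determinants \cite{NV} and
the sampling algorithm of \cite{HKPV}, although there are no independent
matrix entries here. In their place, Proposition~\ref{PropGauss} shows
that \emph{all} sections of a typical line bundle of degree slightly
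above $g$ have Gaussian amplitudes. Proposition~\ref{PropFlow} then
shows that the step with $n$ points remaining costs an entropy of at
least about $1/(2n)$. The total entropy is at most
\begin{equation}\label{Hdef}
\cH(\Sigma)=-\int\log F\;d\alpha\,d\beta .
\end{equation}
In Theorem~\ref{ThExp} we deduce that $\cH\ge\half\log g-O(\log\log g)$,
and that near equality forces the Gaussian law.

\medskip
Section~\ref{SectRand} establishes near equality for random surfaces.
We use exact formulas of Wilms \cite{Wi} and Wentworth \cite{We} to
express $\cH$ in hyperbolic terms. The terms linear in $g$ cancel, and
Proposition~\ref{PropUpper} bounds what remains by a sum over closed
geodesics. Results of \cite{Mi},\cite{MT},\cite{LW} control this sum and
give Theorem~\ref{ThMain}. We finish with the consequence for
correlation functions and a comparison with general abelian varieties.

\section{The Theta Function on a Riemann Surface}
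\label{SectTheta}

Let $\Sigma=\Gamma\backslash\HH$ be a compact Riemann surface of genus
$g\ge2$, with normalized holomorphic 1-forms $\nu$ and prime form
$E(x,y)$. In the conventions of \cite{TZ1}, the theta function and the
Szeg\"o kernel are
\begin{gather*}
\thab(z|\Omega)=\sum_{m\in\mathbb{Z}^g}
e^{i\pi(m+\alpha).\Omega.(m+\alpha)+(m+\alpha).(z+2\pi i\beta)},\\
S(x,y)=\frac{\thab\left(\int_y^x\nu|\Omega\right)}{\thab(0|\Omega)E(x,y)} .
\end{gather*}
The fermion $2n$-point function is given by Fay's identity \cite{Fay}
\begin{equation}\label{Fayid}
\thab(0|\Omega)\det S(x_i,y_j)=
\thab\Big(\sum_i\int_{y_i}^{x_i}\nu\,\Big|\Omega\Big)
\frac{\prod_{i<j}E(x_i,x_j)E(y_j,y_i)}{\prod_{i,j}E(x_i,y_j)} .
\end{equation}
Riemann's theorem identifies the torus of characteristics with
$\Pic^{g-1}(\Sigma)$, so that $F(L)=0$ exactly when the line bundle $L$
has a non-zero section. In the notation of \cite{Fal},
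$F=2^{g/2}\|\theta\|^2$. Each $\Pic^d(\Sigma)$ carries its Haar
probability measure.

Let $d(x,y)$, $dA$ and $\Delta\ge0$ be the hyperbolic distance, area and
Laplacian. Put $V=4\pi(g-1)$ and $\mu=dA/V$. The norms $\|\cdot\|_p$,
and integrals with no measure indicated, refer to $\mu$. Let $B(x,y)$ be
the kernel of the orthogonal projection onto holomorphic 1-forms in
$L^2(dA)$, and let $\mu_{\Ar}=B(x,x)dA/g$. The Green function is defined
by
\[
\Delta G(\cdot,y)=-4\pi(\delta_y-V^{-1}),\qquad\int G(\cdot,y)=0 .
\]
Off the diagonal we have Schiffer's formula
$B=\pi^{-1}\partial_x\bar\partial_yG$. The corresponding kernels on
$\HH$ are $G_0$ and $B_0$. In terms of $t=\tanh^2(d/2)$, they and the
radial area element are
\begin{equation}\label{plane}
G_0=\log t,\qquad|B_0|=\frac{1-t}{4\pi},\qquad dA=\frac{4\pi\,dt}{(1-t)^2}.
\end{equation}

Fix $A\ge2$. We call $\Sigma$ \emph{$A$-expanding} if its systole and
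the first positive eigenvalue of $\Delta$ are both at least $1/A$. Until
Subsection~\ref{SubWP}, $\Sigma$ is $A$-expanding and $g$ is large in
terms of $A$. The positive constants $c,C$ and all implied constants
depend only on $A$. We write
\[
\Lambda=\log g .
\]
The systole bound implies that $|B|\le C$, and that a ball of radius $r$
in $\HH$ contains at most $Ce^r$ points of any $\Gamma$-orbit.

Fix a smooth function $0\le\chi\le1$, equal to $1$ on $(-\infty,0]$ and
to $0$ on $[1,\infty)$. Define radial kernels $G_R$ and $m_R$ on $\HH$,
and a constant $\epsilon_R$, by
\[
G_R=G_0\,\chi(d-R),\qquad\Delta G_R=-4\pi(\delta_0-m_R),\qquad
\epsilon_R=-\frac1V\int_\HH G_R\,dA ,
\]
where $\delta_0$ is the Dirac kernel. Then $0\le\epsilon_R\le CR/V$, and
$m_R$ has integral $1$ and is supported in $R\le d\le R+1$.

\begin{lemma}\label{LemGreen}
There is $C_1\ge8A$ such that, for $R=C_1\Lambda$,
\begin{equation}\label{images}
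G(x,y)=\sum_{\gamma\in\Gamma}G_R(\gamma x,y)+\epsilon_R+O(g^{-10}),\quad
\sum_{\gamma\in\Gamma}m_R(\gamma x,y)=\frac1V+O(g^{-10}).
\end{equation}
The errors are smooth, and their first and second derivatives are also
$O(g^{-10})$. Moreover, for some $\epsilon=C\Lambda/g$ and all $y$,
\begin{equation}\label{Gbounds}
G\le\epsilon,\qquad\|G(\cdot,y)\|_1\le2\epsilon,\qquad
\|\partial_yG(\cdot,y)\|_1\le\epsilon .
\end{equation}
\end{lemma}

\pf The Selberg transform $\widehat m_R(\lambda)$ is the integral of
$m_R$ against the spherical function, which is $O(e^{-cd})$ for
$\lambda\ge1/A$. Since $\Delta^4m_R=O(e^{-R})$ on a shell of area
$O(e^R)$, we have $\widehat m_R(\lambda)=O(\lambda^{-4}e^{-cR})$. The
two errors in \eqref{images} are the kernels of
$-4\pi\Delta^{-1}\widehat m_R(\Delta)$ and $\widehat m_R(\Delta)$ on the
orthogonal complement of the constants. By the systole bound and
elliptic regularity, $(1+\Delta)^{-2}:L^2(dA)\to C^2$ has norm $O(1)$.
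Both kernels and their first two derivatives are therefore
$O(e^{-cR})$, and we take $C_1$ large. The first and third bounds in
\eqref{Gbounds} follow from $G_R\le0$ and
$\int_\HH|\nabla G_R|dA\le CR$. The second follows from the first,
because $G$ has mean zero.
\epf

Let $2\le N\le g$. Almost every $M\in\Pic^{g-1+N}(\Sigma)$ is base point
free with $\dim H^0(M)=N$, and we consider only such $M$. If
$M=L(y_1+\dots+y_N)$ with $F(L)\neq0$ and distinct $y_j$, then the
Szeg\"o kernels $S(\cdot,y_j)$ of $L$ form a basis of $H^0(M)$. Give $M$
a Hermitian metric with Chern form $g\mu_{\Ar}+(N-1)\mu$, and give
$H^0(M)$ the $L^2(\mu)$ inner product. For an effective divisor $\dv$
put
\[
f_\dv=\sum_{z\in\dv}G(\cdot,z)-gv,\qquad v(x)=\int G(x,y)\,d\mu_{\Ar}(y).
\]
If $s\in H^0(M)$ has divisor $\dv$, then $\log|s|^2-f_\dv$ is harmonic
and so constant. The curvature is $O(dA)$, so the sub-mean value
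inequality gives
\begin{equation}\label{sup}
\|s\|_\infty\le Cg\|s\|_1 .
\end{equation}
We use the following known form of \eqref{Fayid}
\cite{Fal},\cite{ABMNV}. It was applied to random sections in
fixed genus in \cite{Z}.

\begin{proposition}\label{PropBos}
Let $s_1,\dots,s_N$ be an orthonormal basis of $H^0(M)$. Let $q$ be the
probability density on $(\Sigma^N,\mu^N)$ proportional to
$\exp\sum_{i<j}G(z_i,z_j)$. Then
\begin{equation}\label{bos}
\frac{1}{N!}|\det s_i(z_j)|^2=\frac{F(M(-z_1-\dots-z_N))}{Z(M)}\,q(z),
\end{equation}
where $Z(M)>0$ has mean $1$ over $M$.
\end{proposition}

\pf Fix general $z_2,\dots,z_N$. By Riemann's theorem, both sides vanish
in $z_1$ on the divisor of the unique section of $M$, up to scale, that
vanishes at these points. Both have curvature $g\mu_{\Ar}+(N-1)\mu$ in
$z_1$. Their ratio is thus independent of $z_1$, and by symmetry it is
constant. The left side has integral $1$, so $Z(M)=\int Fq\,d\mu^N$.
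This has mean $1$ by translation invariance.
\epf

\section{The Theta Function on an Expanding Riemann Surface}
\label{SectExp}

\subsection{The Coulomb Gas Martingale}

We fix
\[
N=\lfloor g\Lambda^{-100}\rfloor,\qquad\delta=\Lambda^{-21},\qquad
m_0=\lceil\Lambda^{30}\rceil ,
\]
so that $N\epsilon\le C\Lambda^{-99}$. Until Theorem~\ref{ThExp} we also
assume that $\cH\le\Lambda$.

Choose $M$ from Haar measure and, independently, $(z_1,\dots,z_N)$ with
density $q$. Then $L=M(-z_1-\dots-z_N)$ is Haar distributed. We reveal
the points in the order $z_N,\dots,z_1$, and let $\cF_n$ be generated by
$M,z_N,\dots,z_{n+1}$. Let $p_n$ be the conditional density of $z_n$
given $\cF_n$. Let $H_n\subset H^0(M)$ be the space of sections vanishing
at $z_N,\dots,z_{n+1}$, which has dimension $n$ almost surely. Let
$b_n=\frac1n\sum|s|^2$, summed over an orthonormal basis of $H_n$. We
compare the probability densities $b_n$ and $p_n$ by means of
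\[
u_n=b_n-p_n,\qquad W_n=\frac{b_n(z_n)}{p_n(z_n)},\qquad
D_n=\int p_n\Phi(b_n/p_n),
\]
where $\Phi(w)=w-1-\log w\ge0$. Thus $\E[W_n|\cF_n]=1$, and
$D_n=-\E[\log W_n|\cF_n]$ is a relative entropy. By the Gram--Schmidt
process, the left side of \eqref{bos} is $\prod b_n(z_n)$. Hence
\begin{equation}\label{budget}
F(L)=Z(M)\prod_{n=1}^NW_n,\qquad
\sum_{n=1}^N\E D_n=\cH+\E\log Z\le\cH ,
\end{equation}
where $-\cH\le\E\log Z\le0$ by Jensen's inequality. We shall use the
standard inequalities
\begin{equation}\label{ent}
\|u_n\|_1^2\le2D_n,\quad\int(\sqrt{b_n}-\sqrt{p_n})^2\le D_n,\quad
p\,\Phi(b/p)\ge\frac{(b-p)^2}{2(p+|b-p|)} .
\end{equation}
The gas is dilute, and Dobrushin's argument \cite{D} gives the following.

\begin{lemma}\label{LemGas}
We have $p_n\le e^{N\epsilon}$ and $\|p_n-1\|_1\le CN\epsilon$. For
$n\ge2$ we have $\E[p_{n-1}|\cF_n]=p_n$ and
$\|p_{n-1}-p_n\|_1\le C\epsilon$.
\end{lemma}

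\pf The density of one point given all the others is $w/\int w$, where
$w=\exp\sum_jG(\cdot,z_j)$. Here $w\le e^{N\epsilon}$, and $\int w\ge1$
by Jensen's inequality. Averaging gives the first two bounds. By
\eqref{Gbounds}, moving one of the other points changes $w/\int w$ by at
most $C\epsilon$ in $L^1$.

Condition on $\cF_n$ and take two values of $z_n$. Couple the two
resulting laws of $(z_1,\dots,z_{n-1})$ so as to minimize the expected
number $(n-1)t$ of disagreeing coordinates. Optimally resampling one
coordinate gives another coupling. By minimality, each coordinate
therefore disagrees with probability at most $C\epsilon(1+Nt)$. Hence
$t\le C\epsilon$, and the two resulting densities $p_{n-1}$ differ by at
most $C\epsilon$ in $L^1$. Finally, $p_n$ is the average of $p_{n-1}$
over $z_n$ because $q$ is symmetric.
\epf

\subsection{Gaussian Sections}

We next show that every linear combination of $N$ Szeg\"o kernels has a
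nearly Gaussian amplitude. The statement is modeled on the theorem of
Backhausz and Szegedy \cite{BaS} on eigenvectors of random regular
graphs, and as there the variance is left undetermined. On the disk, the
relation between the Bergman point process and Gaussian functions is due
to Peres and Vir\'ag \cite{PV}.

We need a theorem of Pemantle and Peres \cite[Section~3]{PP}. Suppose
that a function $f$ of finite point configurations changes by at most
$1$ when a point is added or removed. For a determinantal process with
Hermitian kernel and an expected number $g$ of points,
\begin{equation}\label{PPineq}
\mathbb{P}(|f-\E f|\ge a)\le5\exp\left(-\frac{a^2}{16(a+2g)}\right).
\end{equation}

\begin{proposition}\label{PropGauss}
There is a set $\cG\subset\Pic^{g-1+N}(\Sigma)$ of measure at least
$1-\Lambda^{-2}$ with the following property. For $M\in\cG$, every unit
vector of $H^0(M)$ is within distance $1/g$ of a unit vector $s$ such
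that, for some $\sigma>0$,
\begin{equation}\label{gauss}
\sup_{u\ge0}\left|\mu(|s|^2>u)-e^{-u/\sigma}\right|\le\delta .
\end{equation}
\end{proposition}

\pf Put $\eta=\Lambda^{-22}$, and let
$\psi_a(t)=\min(1,(t-a)_+/\eta)$ for $a\in\eta\mathbb{Z}$. Let $\pi_\dv$
be the distribution of $f_\dv$ under $\mu$.

\emph{Step 1: most sections have the same distribution.}
Let $\dv$ be the effective divisor of a Haar distributed bundle of
degree $g$, and put $\bar\pi=\E\pi_\dv$. The Abel--Jacobi map on
$\Sigma^g$ has real Jacobian proportional to $|\det\nu_i(x_j)|^2$. Thus
$\dv$ is the determinantal process with kernel $B$. By \eqref{Gbounds},
$\int\psi_a\,d\pi_\dv$ changes by at most $2\epsilon/\eta$ when a point
is added or removed. By \eqref{PPineq}, these integrals are within
$\eta$ of their means for all $|a|\le g$, except with probability
\begin{equation}\label{rare}
Cg\eta^{-1}\exp\left(-c\eta^4/(g\epsilon^2)\right)\le\exp(-cg\Lambda^{-90}).
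\end{equation}
Also $\|f_\dv\|_1\le4g\epsilon$, so $\pi_\dv$ and $\bar\pi$ have mass at
most $\eta$ outside $[-g/2,g/2]$. Hence their L\'evy distance is at most
$3\eta$, except with probability \eqref{rare}. Adding $N-1$ points to
$\dv$ moves $\pi_\dv$ by at most $\sqrt{2N\epsilon}\le\eta$.

Call a section of $M$ \emph{regular} if the distribution attached to its
divisor is within L\'evy distance $4\eta$ of $\bar\pi$. Choose
$x=(x_1,\dots,x_{N-1})$ from $\mu^{N-1}$, independently of $M$, and let
$[s_x]\in\mathbb{P}H^0(M)$ be the section vanishing at these points. The
bundle $M(-\sum x_i)$ is Haar distributed of degree $g$. So $s_x$ is
regular, except with probability \eqref{rare}.

\emph{Step 2: regular sections are dense.}
Fix $M$. By Bertini's theorem, almost every unit section $s$ has simple
zeros. The derivative of the zeros with respect to $[s]$ is
\[
J:s^\perp\to\bigoplus_{s(z)=0}T_z\Sigma,\qquad Jt=(a_z),\quad
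a_z=-t(z)/\nabla s(z).
\]
The function $t/s-\sum_za_z\partial_zG(\cdot,z)$ is harmonic with
removable singularities, so it equals a constant $\lambda$. For a unit
vector $t\perp s$, the bounds \eqref{sup} and \eqref{Gbounds} give
\[
1\le\|t-\lambda s\|_2\le Cg\|s\|_\infty\|t/s-\lambda\|_1
\le Cg^2\epsilon\sum_z|a_z|\le g^3|Jt| .
\]
Each ordered choice of $N-1$ zeros of $s$ with non-zero Jacobian gives a
local inverse of $x\mapsto[s_x]$. We sum over these choices using the
Cauchy--Binet formula. With respect to the unitarily invariant
probability measure, the law of $[s_x]$ then has density at least
\[
(\pi/V)^{N-1}\det(J^*J)\ge g^{-CN}.
\]
A ball of radius $1/g$ has invariant measure at least $(2g^2)^{1-N}$,
and so contains $[s_x]$ with probability at least $g^{-CN}$. Therefore
the set of $M$ for which some such ball contains no regular section has
measure at most $g^{CN}\exp(-cg\Lambda^{-90})\le1/g$.

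\emph{Step 3: the distribution is Gaussian.}
Since $Nb_N-nb_n\ge0$, we have $\|b_N-b_n\|_1\le2(N-n)/N$. By
\eqref{budget}, some $n>N-\sqrt N$ has $\E D_n\le\Lambda/\sqrt N$. Hence
\eqref{ent} and Lemma~\ref{LemGas} give
$\E\|b_N-1\|_1\le C\Lambda^{-99}$. Let $\cG$ consist of the $M$ not
excluded in Step~2 for which $\|b_N-1\|_1\le\eta$. It has the required
measure.

Let $M\in\cG$, and let $s$ be uniform on the unit sphere of $H^0(M)$.
Uniformly in $u\geq0$,
\[
\E\,\mu(|s|^2>u)=\int\left(1-\frac{u}{Nb_N}\right)_+^{N-1}=e^{-u}+O(\eta).
\]
The function $s\mapsto\int\psi_a(|s|)$ is $\eta^{-1}$-Lipschitz. By the
Poincar\'e inequality on the sphere, its variance is $O(1/(N\eta^2))$.
So for some $s$ these integrals are within $\eta$ of their means for all
$0\le a\le\Lambda$. A regular unit section $s'$ within $1/g$ of this $s$
satisfies $\mu(|s'|^2>u)=e^{-u}+O(\eta)$ for all $u\geq0$.

It follows that $\bar\pi$ is within L\'evy distance $C\eta$ of a
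translate of the law of $\log\xi$, where $\xi$ is a standard exponential
variable. The same then holds for the law of $\log|s|^2$, for every
regular $s$. Since $\log\xi$ has a bounded density, the distribution
functions differ by at most $C\eta\le\delta$. This is \eqref{gauss}.
\epf

For a unit section $s$ we define
\[
\tau(s)=\int_{|s|^2>\Lambda}|s|^2,\qquad
h_s=(|s|^2-1)\,\mathbf{1}_{|s|^2\le\Lambda}.
\]
We also introduce the convex, $T$-Lipschitz function $\rho_T$ given by
$\rho_T(u)=u^2/2$ for $|u|\le T$ and by $\rho_T(u)=T|u|-T^2/2$
otherwise.

\begin{lemma}\label{LemMom}
Let $M\in\cG$ and $T\ge\Lambda$. All unit sections $s,t$ of $M$ satisfy
\begin{align}
\int\rho_T(|s|^2-1)&\ge\half+(T-1)\tau(s)-CT^2\delta,\label{var}\\
\left|\int h_sh_t\right|&\le2|\langle s,t\rangle|^2+3\tau(s)\tau(t)
+C\Lambda^2\delta.\label{cov}
\end{align}
\end{lemma}

\pf Markov's inequality at $u=4$ shows that $\sigma\le4$ in
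\eqref{gauss}. Hence $\mu(|s|^2>\Lambda)\le2\delta$ for every unit
section. Let $w$ be a section with $\|w\|_2\le2$. Integrating
\eqref{gauss} gives $\sigma'\le16$ such that
$\int\min(|w|^2,4\Lambda)^k=k!\,\sigma'^k+O(\Lambda^2\delta)$ for
$k=1,2$. So if $|w|^2\le4\Lambda$ on a set $X$ with
$\mu(X)\ge1-4\delta$, then
\begin{equation}\label{fourth}
\int_X|w|^4=2\Big(\int_X|w|^2\Big)^2+O(\Lambda^2\delta).
\end{equation}
For $w=s$ and $X=\{|s|^2\le\Lambda\}$, this gives
$\int_X(|s|^2-1)^2\ge1-2\tau(s)-C\Lambda^2\delta$. Off $X$ we use
$\rho_T(u)\ge Tu-T^2/2$, and \eqref{var} follows.

Now let $X=\{|s|^2\le\Lambda,\ |t|^2\le\Lambda\}$. Put
$a=1-\int_X|s|^2$, $a'=1-\int_X|t|^2$ and $b=\int_Xs\bar t$. Average
\eqref{fourth} over $w=s+e^{i\theta}t$, and subtract the cases $w=s$ and
$w=t$. We obtain
$\int_X|s|^2|t|^2=(1-a)(1-a')+|b|^2+O(\Lambda^2\delta)$, that is,
\[
\int h_sh_t=aa'+|b|^2+O(\Lambda^2\delta).
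\]
Since $|b|\le|\langle s,t\rangle|+\sqrt{aa'}$, with
$a\le\tau(s)+2\Lambda\delta$ and $a'\le\tau(t)+2\Lambda\delta$, this
proves \eqref{cov}.
\epf

\subsection{The Entropy of One Step}

Write $\E'$ for expectation conditioned on $M\in\cG$. This conditioning
does not affect conditional expectations given $\cF_n$. From
\eqref{budget} we have
\begin{equation}\label{budget2}
\sum_{n=1}^N\E'D_n\le\cH+\E\log Z+1\le2\Lambda .
\end{equation}
We measure $u_m$ by the truncated quadratic quantity
\[
U_m=\int\rho_{\kappa_m}(u_m),\qquad\kappa_m=\Lambda^{3/2}m^{-1/2}.
\]

\begin{proposition}\label{PropFlow}
For $m_0\le m\le N$ we have
\[
\E'\left(\frac1{2m}-\frac1{2N}-U_m\right)_+\le\frac{C}{m\Lambda}.
\]
\end{proposition}

\pf We derive one inequality and apply it twice. Let $T=\Lambda$ or
$T=\Lambda^{10}$, let $m_0/2\le m\le N$, and put
$\kappa=\Lambda\sqrt{T/m}$. Then $\kappa\le1$ and $m\kappa/2\ge T$.
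Since $p_n\le2$, the last inequality of \eqref{ent} gives
\begin{equation}\label{crude}
\int\rho_\kappa(u_n)\le6D_n,\qquad\mu(S_n)\le24D_n/\kappa^2
\quad\mbox{for }S_n=\{|u_n|>\kappa/2\}.
\end{equation}

\emph{Step 1: the increment.}
Let $m<n\le N$. Let $k_z\in H_n$ be a unit vector orthogonal to the
sections in $H_n$ that vanish at $z$, and write $k=k_{z_n}$. Then
$(n-1)b_{n-1}=nb_n-|k|^2$. For unit $s\in H_n$, the reproducing property
gives
\begin{equation}\label{repr}
\int|k_z(x)|^2b_n(z)\,d\mu(z)=b_n(x),\qquad
\int|\langle k_z,s\rangle|^2b_n(z)\,d\mu(z)=\frac1n .
\end{equation}
We have
\[
(n-1)(u_{n-1}-u_n)=b_n-|k|^2-(n-1)(p_{n-1}-p_n).
\]
By Lemma~\ref{LemGas}, this is within $\|u_n\|_1+\delta$ of $1-|k|^2$ in
$L^1$. For real $u,y$ we have
\[
\rho_\kappa(u+y)\ge\rho_\kappa(u)+\rho_\kappa'(u)y
+\mathbf{1}_{|u|\le\kappa/2}\,\rho_{\kappa/2}(y),
\]
and $\rho_{\kappa/2}(y)\ge(n-1)^{-2}\rho_T((n-1)y)$. We integrate these
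inequalities and apply \eqref{var} to find
\begin{equation}\label{step}
\int\rho_\kappa(u_{n-1})-\int\rho_\kappa(u_n)\ge
\frac{\kappa(Y_n-Y_n')}{n-1}+\frac{\half+(T-1)\tau(k)-e_n}{(n-1)^2}.
\end{equation}
Here $f=\rho_\kappa'(u_n)/\kappa$ is $\cF_n$-measurable with $|f|\le1$,
and
\begin{gather*}
Y_n=\int f\,(b_n-|k|^2),\qquad Y_n'=(n-1)\int f\,(p_{n-1}-p_n),\\
e_n=CT^2\delta+T\|u_n\|_1+T\int_{S_n}(1+|k|^2).
\end{gather*}

\emph{Step 2: the error terms.}
By Lemma~\ref{LemGas}, $|Y_n'|\le\delta$ and $\E[Y_n'|\cF_n]=0$.
Replacing the density $p_n$ of $z_n$ by $b_n$ changes the mean of a
function bounded by $1$ by at most $\|u_n\|_1$. So \eqref{repr},
\eqref{crude} and \eqref{ent} give
\begin{equation}\label{en}
\E[e_n|\cF_n]\le C\left(T^2\delta+TD_n^{1/2}+m\Lambda^{-2}D_n\right).
\end{equation}
Put $\tau_n=\E[\tau(k)|\cF_n]$ and
$\omega_n=\tau_n+n^{-1/2}+D_n^{1/4}+\Lambda^2\delta$. Note that
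$\|u_n\|_1\le\min(2,\sqrt{2D_n})\le C\omega_n$. We claim that
\begin{equation}\label{Yn}
\E[Y_n^2|\cF_n]\le C\omega_n,\qquad
\big|\E[Y_n|\cF_n]\big|\le C(\omega_nD_n)^{1/2}.
\end{equation}

Indeed, $|Y_n|\le\|b_n-1\|_1+\tau(k)+|\int fh_k|$. Let $k'$ be a
conditionally independent copy of $k$. By \eqref{repr},
$\E[|\langle k,k'\rangle|^2|\cF_n]\le1/n+\|u_n\|_1$. The
Cauchy--Schwarz inequality in $L^2(\mu^2)$ and \eqref{cov} then give
\[
\E\Big[\Big(\int fh_k\Big)^2\Big|\cF_n\Big]\le
\E\Big[\Big(\int h_kh_{k'}\Big)^2\Big|\cF_n\Big]^{1/2}\le C\omega_n .
\]
This proves the first bound in \eqref{Yn}. For the second, regard $Y_n$
as a function of $z_n$. We have $|Y_n|\le2$, and $\int Y_nb_n=0$ by
\eqref{repr}. Hence
\[
\Big(\int Y_np_n\Big)^2=\Big(\int Y_nu_n\Big)^2
\le D_n\int Y_n^2(\sqrt{b_n}+\sqrt{p_n})^2
\le D_n\Big(4\int Y_n^2p_n+8\|u_n\|_1\Big),
\]
which is at most $C\omega_nD_n$.

\emph{Step 3: summation.}
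All sums below are over $m<n\le N$. The weights $a_n=m/(n-1)^2$ satisfy
$a_n\le1/m$ and $1-m/N\le\sum a_n\le2$. By \eqref{budget2} and
H\"older's inequality,
\[
\sum a_n\E'D_n\le\frac{2\Lambda}{m},\quad
\sum a_n\E'D_n^{1/2}\le C\Lambda^{-14},\quad
\sum a_n\E'D_n^{1/4}\le C\Lambda^{-7}.
\]
Put $\bar\tau(m)=\sum a_n\E'\tau_n$, which does not depend on $T$. Then
$\sum a_n\E'\omega_n\le\bar\tau(m)+C\Lambda^{-7}$, and
$\sum a_n\E'e_n\le C/\Lambda$ by \eqref{en}. Multiplying \eqref{step} by
$m$ and summing gives
\begin{equation}\label{summed}
m\int\rho_\kappa(u_m)\ge\half-\frac{m}{2N}+(T-1)\sum a_n\tau(k_{z_n})+\Xi ,
\end{equation}
where $\Xi=\Lambda\sqrt T\sum\sqrt{a_n}\,(Y_n-Y_n')-\sum a_ne_n$. Split
the first sum in $\Xi$ into its martingale part and its conditional
means. We bound the martingale part in $L^2$ using \eqref{Yn}. We bound
the conditional means using \eqref{Yn}, \eqref{budget2} and the
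Cauchy--Schwarz inequality. The result is
\begin{equation}\label{Xi}
\E'|\Xi|\le C\left(T\Lambda^3(\bar\tau(m)+\Lambda^{-7})\right)^{1/2}+C/\Lambda .
\end{equation}

Now let $m\ge m_0$. By \eqref{budget2}, some $m'\in[m/2,m]$ has
$m'\E'D_{m'}\le4\Lambda$. Take expectations in \eqref{summed} at $m'$
with $T=\Lambda^{10}$. By \eqref{crude} and \eqref{Xi},
\[
T\bar\tau(m')\le C\Lambda+C\left(\Lambda^3T\bar\tau(m')+\Lambda^6\right)^{1/2}.
\]
Thus $T\bar\tau(m')\le C\Lambda^3$, and so
$\bar\tau(m)\le2\bar\tau(m')\le C\Lambda^{-7}$. Finally, apply
\eqref{summed} at $m$ with $T=\Lambda$. Then $\kappa=\kappa_m$, and
\eqref{Xi} gives $\E'|\Xi|\le C/\Lambda$. The proposition follows.
\epf

\subsection{The Central Limit Theorem}

We now compare Proposition~\ref{PropFlow} with the total entropy. Recall
$\cK$ and $\cH$ from \eqref{Kdef} and \eqref{Hdef}.

\begin{theorem}\label{ThExp}
Every $A$-expanding surface of sufficiently large genus satisfies
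\[
\cH(\Sigma)\ge\half\log g-C\log\log g .
\]
Along any sequence of $A$-expanding surfaces with $g\to\infty$ and
$\cH(\Sigma)\le\half\log g+o(\sqrt{\log g})$, we have
$\cK(\Sigma)\to0$.
\end{theorem}

\pf For both statements we may assume that $\cH\le\Lambda$. Sums over
$m$ run over $m_0\le m\le N$, so that $\sum1/m=\Lambda+O(\log\Lambda)$.
Write $D_m=D_m'+D_m''$, where $D_m''$ is the part of the integral on
which $|b_m/p_m-1|>1/\Lambda$. We first show that
\begin{equation}\label{UD}
U_m\le(1+\Lambda^{-1})D_m'+\tfrac23D_m''.
\end{equation}
By \eqref{ent}, the ratio of $\rho_{\kappa_m}(u_m)$ to
$p_m\Phi(b_m/p_m)$ is at most $6\kappa_m\Lambda^2\le\frac23$ where
$|u_m|>\Lambda^{-2}$. Elsewhere the ratio is at most
$p_m+|u_m|\le1+\Lambda^{-1}$. If in the latter case
$|b_m/p_m-1|>1/\Lambda$, then $p_m\le1/\Lambda$ and the ratio is again
at most $\frac23$. This proves \eqref{UD}.

Put $Q_m=(1+\Lambda^{-1})D_m-U_m$, so that $Q_m\ge D_m''/3\ge0$.
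Proposition~\ref{PropFlow} gives $\sum\E'(1/(2m)-U_m)_+\le C$. Combining
this with \eqref{budget2}, we find
\begin{equation}\label{saturate}
-\E\log Z+\sum_{n<m_0}\E'D_n+\sum\E'Q_m
+\sum\E'\Big|U_m-\frac1{2m}\Big|\le\cE ,
\end{equation}
where $\cE=\cH-\Lambda/2+C\log\Lambda$. Each of the four terms on the
left is non-negative. This proves the lower bound for $\cH$. Increasing
$C$, we may suppose that $\cE\ge1$. Then \eqref{saturate} also gives
\begin{equation}\label{conc}
\sum\E'D_m''+\sum\E'\Big|D_m'-\frac1{2m}\Big|\le C\cE .
\end{equation}

Let $O_1(\cE)$ denote a random variable $X$ with $\E'|X|\le C\cE$. A
positive random variable $X$ of mean $1$ satisfies
$\E|\log X|\le2-\E\log X$. So $\log Z$ and $\sum_{n<m_0}\log W_n$ are
$O_1(\cE)$ by \eqref{saturate}. For the remaining factors in
\eqref{budget} we write $\log W_m=(W_m-1)-\Phi(W_m)$. Let $I_m$ be the
indicator of $|W_m-1|\le1/\Lambda$.

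The sum $\sum(\Phi(W_m)I_m-D_m')$ is a martingale with variance at most
$C\Lambda^{-2}\sum\E'D_m\le C$. Together with \eqref{conc}, this gives
\[
\sum\Phi(W_m)=\Lambda/2+O_1(\cE).
\]
Next, split $W_m-1$ into three parts, according as its absolute value
lies in $[0,1/\Lambda]$, $(1/\Lambda,1]$ or $(1,\infty)$. Center each
part conditionally on $\cF_m$. The second part has conditional variance
at most $CD_m''$, and the third has conditional absolute mean at most
$CD_m''$. Their sums over $m$ are therefore $O_1(\cE)$. If $\xi_m$
denotes the first centered part, then
\begin{equation}\label{final}
\log F(L)=-\Lambda/2+\sum\xi_m+O_1(\cE).
\end{equation}

We have $|\xi_m|\le2/\Lambda$ and
$\E[(W_m-1)^2I_m|\cF_m]=2D_m'(1+O(1/\Lambda))$. The conditional mean of
$(W_m-1)I_m$ is at most $1/\Lambda$ in absolute value. It is also at
most $C\Lambda D_m''$, since it is minus the conditional mean of
$(W_m-1)(1-I_m)$. Its square is thus at most $CD_m''$. By \eqref{conc},
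\[
\sum\E[\xi_m^2|\cF_m]=\Lambda+O_1(\cE).
\]
Along the given sequence $\cE=o(\sqrt\Lambda)$. The martingale central
limit theorem \cite{Br} therefore shows that $\Lambda^{-1/2}\sum\xi_m$
tends in law to a standard Gaussian. Since the measure of $\cG$ tends to
$1$, the result follows from \eqref{final}.
\epf

\section{The Theta Function on a Random Riemann Surface}
\label{SectRand}

\subsection{The Mean Value in Hyperbolic Terms}

Recall the function $v$ of Section~\ref{SectTheta}, and put
$v_0=\int v\,d\mu_{\Ar}$. Twice the logarithmic Arakelov Green function
is
\[
G_{\Ar}(x,y)=G(x,y)-v(x)-v(y)+v_0 .
\]
Define $r(x)=\lim_{y\to x}(G-G_0)(x,y)$. The Arakelov metric is
$e^{2\sigma}$ times the hyperbolic metric, where
\begin{equation}\label{sigma}
2\sigma(x)=\lim_{y\to x}\left(G_{\Ar}(x,y)-\log d(x,y)^2\right)
=r(x)-\log4-2v(x)+v_0 .
\end{equation}
Let $\delta_F$ be Faltings' invariant \cite{Fal}. The Kawazumi--Zhang
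invariant is $\varphi=-\iint G_{\Ar}|B|^2dA\,dA$. Let $\cZ$ be the
Selberg zeta function, and let $V_{\Ar}$ be the Arakelov area. We use
four known formulas:
\begin{align}
12\cH&=\delta_F-2\varphi+8g\log2\pi-6g\log2,\label{Wilms}\\
\delta_F&=(1-g)c_0+gc_1-6\log\frac{\det'\Delta_{\Ar}}{V_{\Ar}},\label{Went}\\
\log\frac{\det'\Delta_{\Ar}}{V_{\Ar}}&=\log\frac{\det'\Delta}{V}
-\frac1{12\pi}\int(|\nabla\sigma|^2-2\sigma)\,dA,\label{Pol}\\
\log{\det}'\Delta&=\log\cZ'(1)
+(g-1)\left(4\zeta'(-1)-\tfrac12+\log2\pi\right),\label{Sar}
\end{align}
where $c_0=1-24\zeta'(-1)-6\log2\pi-2\log2$ and $c_1=-8\log2\pi$.
Equation \eqref{Wilms} is \cite[Theorem~1.1]{Wi} in our normalization,
and \eqref{Went} is the bosonization formula with Wentworth's constant
\cite{We}.\footnote{The additive constant used in \cite{JK},\cite{JKSS}
is different. As a check on \eqref{Went}, $c_1$ reproduces Faltings'
value of $\delta_F$ for an elliptic curve, and $c_0$ is
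$6\log(\det'\Delta/\mathrm{Area})$ for the Arakelov sphere, which is
round of area $\pi e$.}
Equation \eqref{Pol} is Polyakov's formula \cite{OPS}, and \eqref{Sar}
is from \cite{Sa}.

\begin{lemma}\label{LemMean}
An $A$-expanding surface satisfies
\[
\cH=\half\log g-\half\log\cZ'(1)+\frac{I}{6}
+O\Big(1+\int|\nabla r|^2dA\Big),
\]
where
\[
I=\iint G|B|^2dA\,dA+g-1-\frac1{4\pi}\int r\,dA .
\]
\end{lemma}

\pf The function $v$ has mean zero, and
$\Delta v=-4\pi(B(x,x)/g-1/V)=O(1/g)$. The spectral gap gives
$-4\pi v_0=\int|\nabla v|^2dA=O(1/g)$. Since
$\int|B(x,y)|^2dA(y)=B(x,x)$, we have
$\varphi=-\iint G|B|^2dA\,dA+gv_0$. Now substitute
\eqref{sigma} and \eqref{Went}--\eqref{Sar} into \eqref{Wilms}. The
explicit constants contribute $O(1)$ plus $g-1$ times
\[
c_1-c_0-24\zeta'(-1)+3-6\log2\pi+2\log4+8\log2\pi-6\log2=2 .
\]
Hence $12\cH=6\log V-6\log\cZ'(1)+2I+\frac1{2\pi}\int|\nabla\sigma|^2dA+O(1)$.
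\epf

\subsection{Tangle-Free Surfaces}

Following the terminology of \cite{MT}, we call $\Sigma$
\emph{tangle-free} if, for every $x\in\HH$, the elements
$\gamma\in\Gamma$ with $d(x,\gamma x)<\Lambda/4$ lie in one cyclic
subgroup. With $R$ as in Lemma~\ref{LemGreen}, define
\[
\cS=\sum_{\ell\le3R}e^{-\ell}.
\]
Here and below, $\ell$ runs over the lengths of the oriented primitive
closed geodesics, with multiplicity.

\begin{proposition}\label{PropUpper}
A tangle-free $A$-expanding surface satisfies
\[
\cH\le\half\log g+C(1+\cS).
\]
\end{proposition}

\pf \emph{Step 1: orbit sums.}
Put $R_0=\Lambda/9$. A ball of radius $a\le R_0$ contains at most
$1+4Aa$ points of any orbit. A shell of unit width and radius $a>R_0$ is
covered by $Ce^{a-R_0}$ balls of radius $R_0$, centered on the circle of
radius $a-R_0+2$. Hence, for all $x,y\in\HH$ and $a\ge0$,
\begin{equation}\label{orbit}
\sum_{a\le d(\gamma x,y)\le3R}e^{-d(\gamma x,y)}
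\le C\left(e^{-a/2}+g^{-1/10}\right).
\end{equation}
Write $d_\gamma=d(x,\gamma x)$, and let $\sum'$ denote a sum over
$\gamma\ne1$ with $d_\gamma\le3R$. Suppose that $\gamma$ has translation
length $n\ell$ and that $x$ is at distance $a$ from its axis. Then
$\sinh(d_\gamma/2)=\cosh a\,\sinh(n\ell/2)$, and so
$e^{-d_\gamma}\le Ce^{-n\ell}\cosh^{-2}a$. Unfolding over conjugacy
classes gives
$\int_\Sigma\sum'e^{-sd_\gamma}dA\le C\sum_{\ell\le3R}\ell e^{-s\ell}$
for $s=1$ and $s=9/8$. Consequently
\begin{equation}\label{Qbound}
\int_\Sigma{\sum}'(1+d_\gamma)e^{-d_\gamma}
\left(e^{-d_\gamma/4}+g^{-1/10}\right)dA\le C\cS .
\end{equation}
Let $P(x)=\sum'e^{-d_\gamma}$. Expand $P^2$ and sum first over the more
distant point using \eqref{orbit}. Then \eqref{Qbound} gives
$\int P^2dA\le C\cS$. By Lemma~\ref{LemGreen},
\begin{equation}\label{robin}
r(x)=\sum_{\gamma\ne1}G_R(\gamma x,x)+\epsilon_R+O(g^{-10}),
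\end{equation}
and $|\nabla r|\le CP+O(g^{-10})$. Thus
$\int|\nabla r|^2dA\le C(1+\cS)$.

\emph{Step 2: the integral $I$.}
Lift $B$ to $\HH\times\HH$ and write $B=B_0+B'$. The form $B'(x,\cdot)$
is antiholomorphic and $G_R$ is radial. The mean value property
therefore gives
\[
\int_\HH G_R|B|^2dA(y)=\left(1+8\pi B'(x,x)\right)\int_\HH G_R|B_0|^2dA
+\int_\HH G_R|B'|^2dA(y).
\]
By \eqref{plane}, $\int_\HH G_R|B_0|^2dA=-1/(4\pi)+O(e^{-R})$. Also
$\int_\Sigma B'(x,x)dA=g-V/(4\pi)=1$. We insert \eqref{images} and
\eqref{robin} into $I$ and unfold. The constant $\epsilon_R$ contributes
$g\epsilon_R-(g-1)\epsilon_R$, and we obtain
\begin{equation}\label{Ired}
I=\int_\Sigma\Big(\int_\HH G_R|B'|^2dA(y)
-\frac1{4\pi}\sum_{\gamma\ne1}G_R(\gamma x,x)\Big)dA(x)+O(1).
\end{equation}
Put $k_\gamma=e^{-d(\gamma x,y)}$ if $d(\gamma x,y)\le R+1$, and
$k_\gamma=0$ otherwise. Schiffer's formula and Lemma~\ref{LemGreen} give
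\[
B'=\sum_{\gamma\ne1}B_\gamma+O(g^{-10}),\qquad
B_\gamma=\pi^{-1}\partial_x\bar\partial_y\,G_R(\gamma x,y).
\]
Here $|B_\gamma|\le Ck_\gamma$, and $|B_\gamma|=|B_0(\gamma x,y)|$ when
$d(\gamma x,y)\le R$. Since $|B'|\le C$ and $\int_\HH|G_R|dA\le CR$, the
error term is negligible in \eqref{Ired}. We expand the square.

In the diagonal terms we may replace $|B_\gamma|$ by
$|B_0(\gamma x,y)|$, at a total cost $O(VRe^{-R})$. Consider the
integrable radial kernel
\[
\psi=\frac{t-1-\log t}{4\pi},\qquad t=\tanh^2(d/2).
\]
It satisfies $\Delta\psi=\delta_0-4\pi|B_0|^2$, and $\psi=O(e^{-2d})$
for $d\ge1/A$. Convolving with $G_R$ gives
\[
G_R*|B_0|^2-\frac{G_R}{4\pi}=-\frac1{4\pi}(\Delta G_R)*\psi=\psi-m_R*\psi .
\]
So the diagonal terms and the subtracted sum in \eqref{Ired} combine to
$\sum_{\gamma\ne1}(\psi-m_R*\psi)(\gamma x,x)$. The first part is
$O(P^2+e^{-R})$. The second is $O(1/V)$ by \eqref{images}. Their
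integral over $\Sigma$ is $O(1+\cS)$.

For the off-diagonal terms we use $|G_R|\le Ck_1+C\log_+(1/d)$. The
logarithmic part contributes $O(\int P^2dA)$. The rest is at most a
constant times
\[
\int_\Sigma\int_\Sigma\sum_{\gamma,\gamma',\gamma''\ \mathrm{distinct}}
k_\gamma k_{\gamma'}k_{\gamma''}\,dA\,dA .
\]
We sum over the most distant of the three points using \eqref{orbit}.
Since $\min(k_\gamma,k_{\gamma'})\le e^{-d(\gamma x,\gamma'x)/2}$, the
integrand is at most
\[
C\sum_{\gamma\ne\gamma'}k_\gamma k_{\gamma'}
\left(e^{-d(\gamma x,\gamma'x)/4}+g^{-1/10}\right).
\]
In Fermi coordinates along the geodesic through $x$ and $\gamma x$,
\[
\int_\HH k_1k_\gamma\,dA(y)\le
\iint\frac{da\,ds}{\cosh a\,\cosh s\,\cosh(s-d_\gamma)}
\le C(1+d_\gamma)e^{-d_\gamma},
\]
and the left side vanishes for $d_\gamma>3R$. After unfolding in $y$,
\eqref{Qbound} bounds the off-diagonal terms by $C\cS$. Altogether
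$|I|\le C(1+\cS)$.

\emph{Step 3: the zeta function.}
The hyperbolic part of the heat trace is
\[
K(t)=\sum_\ell\sum_{n\ge1}\frac{\ell}{2\sinh(n\ell/2)}
\frac{e^{-t/4-n^2\ell^2/(4t)}}{\sqrt{4\pi t}} .
\]
With $\gamma_E$ denoting Euler's constant, we have \cite{JK},\cite{N2}
\[
\log\cZ'(1)=\gamma_E+\log t_0-\int_0^{t_0}K(t)\frac{dt}t
-\int_{t_0}^\infty(K(t)-1)\frac{dt}t .
\]
Take $t_0=2A\Lambda$, so that $R\ge4t_0$. For $t\ge t_0$ we have
$K(t)-1\le\mathrm{Tr}\,e^{-t\Delta}-1\le CVe^{-t/A}$. The second
integral is therefore at most $C$. A term of $K$ contributes at most
$1/(n(e^{n\ell}-1))$ to the first integral, as one sees by integrating
over all $t>0$. The terms with $n\ell\le3R$ thus give at most $C\cS$. A
term with $n\ell>3R$ has $n^2\ell^2/(8t_0)\ge3n\ell/2$, and so
contributes $O(\ell e^{-2n\ell})$. There are $O(ge^a)$ closed geodesics
of length at most $a$, so these terms sum to $O(1)$. Hence
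$\log\cZ'(1)\ge-C(1+\cS)$, and Lemma~\ref{LemMean} completes the proof.
\epf

\subsection{Weil--Petersson Random Surfaces}
\label{SubWP}

Now choose $\Sigma$ from the moduli space $\mathcal{M}_g$ with the
Weil--Petersson probability measure. We use three known facts about the
limit $g\to\infty$.
\begin{enumerate}
\item[(a)] For large $A$, the surface is $A$-expanding with probability
at least $1-O(A^{-2})-o(1)$, with an absolute implied constant
\cite{Mi}.
\item[(b)] With probability tending to $1$, every loop of length less
than $\Lambda/4$ is homotopic to a power of the shortest geodesic loop
with the same base point \cite{MT}. So the surface is tangle-free.
\item[(c)] For each $D>0$ there are sets
$\mathcal{M}_g'\subset\mathcal{M}_g$, of probability tending to $1$,
with the following property \cite[Theorem~1.3]{LW}. If $f\ge0$ is
supported in $[0,D\Lambda]$ and $\tilde f(\ell)=\sup_{[\ell-1,\ell+1]}f$,
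then the mean of $\sum_\ell f(\ell)$ over $\mathcal{M}_g'$ is at most
\[
\int_0^\infty\left(f(\ell)+O_D(g^{-1/2})\tilde f(\ell)\right)
\frac{4\sinh^2(\ell/2)}{\ell}\,d\ell .
\]
\end{enumerate}
Combining these with Theorem~\ref{ThExp} and
Proposition~\ref{PropUpper}, we arrive at the main result.

\begin{theorem}\label{ThMain}
For a Weil--Petersson random surface $\Sigma$ of genus $g$, we have
$\cK(\Sigma)\to0$ in probability as $g\to\infty$. In other words, the
distribution over the characteristics of
\[
\frac{1}{\sqrt{\log g}}\left(
\log\left(\det(2\,\mathrm{Im}\,\Omega)^{\half}
\left|\thab(0|\Omega)\right|^2\right)+\half\log g\right)
\]
converges in probability to the standard Gaussian distribution.
Moreover, $(\cH(\Sigma)-\half\log g)/\log\log g$ is bounded in
probability.
\end{theorem}

\pf Fix $\eta>0$. By (a), choose $A$ so that $\Sigma$ is $A$-expanding
with probability at least $1-\eta$ for large $g$. Apply (c) with
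$D=3C_1$ and $f(\ell)=e^{-\ell}$ on $[0,3R]$. The mean of $\cS$ over
$\mathcal{M}_g'$ is then at most $C\log\Lambda$. By (b), Markov's
inequality, Proposition~\ref{PropUpper} and Theorem~\ref{ThExp}, the
surface is $A$-expanding and satisfies
\[
\left|\cH-\half\log g\right|\le C\eta^{-1}\log\log g
\]
with probability at least $1-3\eta$ for large $g$. The second part of
Theorem~\ref{ThExp} applies to every sequence of such surfaces. So the
supremum of $\cK$ over them tends to zero. Since $\eta$ is arbitrary,
the theorem follows.
\epf

\begin{remark}
The theorem applies equally to all fermion correlation functions. Take
any $n$ and any distinct points $x_i,y_j$, which may depend on $\Sigma$.
By \eqref{Fayid}, the squared modulus of
$\thab(0|\Omega)\det S(x_i,y_j)$, divided by its mean over the
characteristics, is a translate of $F$.
\end{remark}

\begin{remark}
The theorem distinguishes typical Jacobians from typical principally
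polarized abelian varieties. For any $\Omega$, Parseval's identity gives
$\int F^2d\alpha\,d\beta=\sum_\lambda e^{-\pi|\lambda|^2}$, summed over
the period lattice. By Siegel's mean value formula for symplectic
lattices (cf.\ \cite{BuS}), this has mean $2$ over the moduli space of
abelian varieties. The Paley--Zygmund inequality then gives $F\ge\half$
with probability at least $\frac18$, in every dimension. On a typical
Jacobian, by contrast, $F=g^{-1/2+o(1)}$ with probability tending
to~$1$.
\end{remark}

\end{document}
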